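\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{epigraph}
\usepackage{enumitem}
\setenumerate[1]{label=(\roman*)}
\usepackage{hyperref}

\newcommand\C{{\mathbb C}}
\newcommand\Q{{\mathbb Q}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\pol}{pol}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{mainproposition}[maintheorem]{Proposition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Nash blowups and sandwiched singularities]{Iterated Nash blowups need not lead to sandwiched singularities}
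\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Hironaka's reduction of surface singularities to sandwiched singularities by Nash blowups does not extend to higher dimension. In every dimension at least twelve we construct a normal complex variety whose iterated Nash blowups, with normalizations inserted at will, always retain a point which is neither sandwiched nor rational. Under normalized Nash blowups the multiplicity of this point grows at least exponentially. The main ingredient is a bound on the poles created by repeated differentiation which is preserved by integral closure. For Nash blowups without normalization we give an example in dimension four.
\end{abstract}

\maketitle

\setlength{\epigraphwidth}{9truecm}
\epigraph{Now, here, you see, it takes all the running you can do, to keep in the same place. If you want to get somewhere else, you must run at least twice as fast as that!}{Lewis Carroll, \emph{Through the Looking-Glass}}

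\section{Introduction}

The Nash blowup of a complex algebraic variety replaces each singular point by the limits of the tangent spaces at nearby smooth points. Semple \cite{Sem} and Nash asked whether its iteration resolves singularities, and Gonz\'alez-Sprinberg \cite{GS} introduced the variant in which every blowup is followed by a normalization. This variant succeeds for surfaces, and the proof has two halves. Hironaka \cite{Hir} showed that the iteration uniformizes every divisorial valuation, in any dimension, and deduced that after finitely many steps a surface has only sandwiched singularities. Spivakovsky \cite{Spi} then resolved those. The purpose of this paper is to show that in higher dimension already the reduction to sandwiched singularities fails.

Castillo, Duarte, Leyton-\'Alvarez, and Liendo \cite{CDLL1} recently proved that neither process resolves all singularities in dimension four or more. They also found a counterexample in dimension three for the process without normalization \cite{CDLL2}; see \cite{Dua} for the history of the subject. Their examples are toric and periodic, in the sense that some affine chart reappears after one or two steps. The singularities which survive are thus rather mild. All the normalized blowups of a toric variety are toric, and the recurring complex fourfold of \cite{CDLL1} maps birationally to $\C^4$.

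It therefore remained possible that Nash blowups always perform the essential part of a resolution, leaving behind singularities which are sandwiched, or toroidal, or at least of bounded multiplicity. To our knowledge, none of these weaker statements had been decided in any dimension greater than two. We disprove all three.

To state our results we need some terminology. A \emph{Nash sequence} of a variety $X$ is a sequence
\[
X=X_0\longleftarrow X_1\longleftarrow X_2\longleftarrow\cdots
\]
in which each $X_{i+1}$ is either the Nash blowup of $X_i$ or the normalization of that blowup. A point of a normal variety is \emph{sandwiched} if some Zariski neighborhood of it admits a birational morphism, not necessarily proper, to a smooth variety. We call a point $p$ of a variety \emph{strongly irrational} if the normalization has a point above $p$ no neighborhood of which admits a birational morphism to a variety with rational singularities. Our main result is the following.

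\begin{maintheorem}\label{thm:main}
For every $d\geq12$ there exists a normal affine complex variety $X$ of dimension $d$ such that, in every Nash sequence of $X$, each variety $X_i$ has a strongly irrational point $p_i$.
\end{maintheorem}

The variety is explicit. For $d=12$ it is the double cover
\begin{equation}\label{eq:X}
s^2=\prod_{j=1}^6\,(t_1+jt_2+j^2t_3)
\end{equation}
of $Z\times Z\times Z$, where $Z$ is the toric fourfold of \cite{CDLL1} and $t_1,t_2,t_3$ are the pullbacks of a suitable monomial on $Z$ by the three projections.

Smooth points, toroidal singularities, quotient singularities, and log terminal singularities are all rational (see \cite[\S3.5]{Ful} and \cite[Chapter~5]{KM}). The theorem therefore has the following consequence.

\begin{maincorollary}\label{cor:main}
In dimension at least twelve, iterated Nash blowups and normalizations do not in general lead to a variety whose singularities are sandwiched, rational, log terminal, toroidal, or of quotient type.
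\end{maincorollary}

As observed in \cite{ALPPT} and \cite{CDLL3} in the toric setting, the iteration can fail either by entering a cycle or by running through infinitely many different singularities. Our example, which is not toric, fails in the second way.

\begin{mainproposition}\label{prop:mult}
The variety of Theorem~\ref{thm:main} can be chosen so that, in the sequence of its normalized Nash blowups, the multiplicity of $(X_i,p_i)$ is at least $\gamma\,2^i$ for some constant $\gamma>0$.
\end{mainproposition}

Let us describe the proof of Theorem~\ref{thm:main}. The self-similarity of $Z$ contracts a certain weight on monomials by a factor $\mu\approx0.426$. Using the same weight on the three factors, we obtain a valuation $\nu$ of the function field of $X$ which is trivial on the function field of the K3 surface defined by \eqref{eq:X}. Such a valuation cannot be centered at a closed point of a variety with rational singularities (Lemma~\ref{lem:obstruction}). It is thus enough to show that its center on each $X_i$ is a closed point.

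A chart of a Nash blowup is obtained by adjoining partial derivatives, and at the $i$-th step a derivative lowers weights by an amount of order $\mu^i$. These losses are summable, so that a function of large weight never reaches weight zero. The same phenomenon for quadratic transforms goes back to Shannon \cite{Sha}. The difficulty comes from normalization, which extracts roots and so divides weights. We deal with it by enclosing the charts of the $X_i$, which we never compute, between toric rings and explicit integrally closed rings defined by a bound on poles. The key result is Proposition~\ref{prop:barrier}, which shows that this bound propagates. It relies on the inequality $2\mu<1$ and on the fact that no quartic passes through the fifteen nodes of the branch curve of the K3 surface.

\medskip
\begin{center}$\diamond$\end{center}
\medskip

When no normalization is performed, a simpler bound suffices and the dimension can be lowered. In the last section we add one variable to the threefold of \cite{CDLL2} without destroying its periodicity, and obtain the following.

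\begin{maintheorem}\label{thm:four}
For every $d\geq4$ there exists an affine complex variety of dimension $d$ each of whose iterated Nash blowups, taken without normalization, has a strongly irrational point.
\end{maintheorem}

Our results leave the reduction to sandwiched singularities open in dimension three, and for normalized Nash blowups in dimensions three to eleven. They do not decide whether normalized Nash blowups resolve threefolds.

\section{Preliminaries on Nash charts}

In this section we describe affine charts of a Nash sequence and recall the example of \cite{CDLL1}. All varieties are irreducible and defined over $\C$, and all valuations are trivial on $\C$.

\medskip

Let $R$ be a finitely generated domain with fraction field $K$, and let $x_1,\dots,x_n\in R$ be a transcendence basis of $K$. Let $\partial_j$ be the derivation of $K$ with $\partial_jx_k=\delta_{jk}$, and denote by $R\langle x\rangle$ the subring of $K$ generated by $R$ and the sets $\partial_jR$. Then $\Spec R\langle x\rangle$ is an open subset of the Nash blowup of $\Spec R$. Indeed, the Nash blowup is the closure of the graph of the Gauss map of any affine embedding \cite{Nob}, so we may use generators $x_1,\dots,x_n,f_1,\dots,f_r$ of $R$. The $n$-planes on which $dx_1\wedge\dots\wedge dx_n\neq0$ form an affine chart of the Grassmannian, in which the Gauss map has coordinates $\partial_jf_k$. By the Leibniz rule these generate $R\langle x\rangle$ over $R$.

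In the toric case this gives the familiar description of \cite{GS,GT}. Let $M$ be a lattice, let $\Sigma$ be a finitely generated submonoid which generates $M$, and let $A\subset\Sigma$ be a basis of $M\otimes\Q$, with dual basis $(a^*)_{a\in A}$. The derivations associated with the monomials $\chi^a$, $a\in A$, are
\[
\partial_a=\chi^{-a}\theta_a,\qquad\text{where}\quad\theta_a\chi^m=a^*(m)\chi^m.
\]
The corresponding chart of the Nash blowup of $\Spec\C[\Sigma]$ is thus $\Spec\C[\Sigma^A]$, where $\Sigma^A$ is generated by $A$ and the differences $m-a$, with $a\in A$, $m$ in a generating set of $\Sigma$, and $a^*(m)\neq0$.

\begin{definition}
A \emph{toric tower} in $M$ is a sequence $(\Sigma_i,A_i)_{i\geq0}$ of pairs as above such that $\Sigma_{i+1}=\Sigma_i^{A_i}$ for all $i$.
\end{definition}

When we write $a\in A_i$, the symbols $a^*$, $\theta_a$, and $\partial_a$ refer to the basis $A_i$. The derivations extend uniquely to any finite extension of the fraction field $\C(M)$ of $\C[M]$.

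\begin{lemma}\label{lem:charts}
Let $(\Sigma_i,A_i)$ be a toric tower in $M$, let $K$ be a finite extension of $\C(M)$, and let $B_0\subset B_1\subset\cdots$ be subrings of $K$ such that $\partial_aB_i\subset B_{i+1}$ for all $a\in A_i$. Let $R_0$ be a finitely generated algebra with fraction field $K$ such that $\C[\Sigma_0]\subset R_0\subset B_0$, and let $(X_i)$ be a Nash sequence of $\Spec R_0$. Assume that this sequence involves no normalization, or that all the $B_i$ are integrally closed in $K$. Then each $X_i$ has an open subset $\Spec R_i$ with
\[
\C[\Sigma_i]\subset R_i\subset B_i,\qquad R_i\subset R_{i+1},\qquad \partial_aR_i\subset R_{i+1}\quad\text{for all }a\in A_i.
\]
\end{lemma}

\begin{proof}
Suppose that $R_i$ has been constructed. It contains the transcendence basis $x=(\chi^a)_{a\in A_i}$. Let $R_{i+1}$ be $R_i\langle x\rangle$, or its integral closure if a normalization is performed at this step. This ring contains $\C[\Sigma_i]\langle x\rangle=\C[\Sigma_{i+1}]$, and it is contained in $B_{i+1}$ by our assumptions.
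\end{proof}

Let $h_1,\dots,h_4$ be the standard basis of $\Z^4$, and set
\[
h_5=(2,3,-2,-1),\qquad h_6=(1,3,-1,-1),\qquad h_7=(1,2,-1,0).
\]
Let $S$ be the monoid generated by $h_1,\dots,h_7$, and let $Z=\Spec\C[S]$. The set $A=\{h_1,h_2,h_3,h_5\}$ is a basis of $\Z^4$. Let $U$ be the automorphism of $\Z^4$ given by
\[
Uh_1=h_3-h_1,\qquad Uh_2=h_4-h_2,\qquad Uh_3=h_4-h_5,\qquad Uh_4=h_1.
\]

\begin{theorem}[{\cite[\S2]{CDLL1}}]\label{thm:CDLL}
The monoid $S$ is saturated in $\Z^4$, and $S^A=US$.
\end{theorem}

In particular $(U^iS,U^iA)$ is a toric tower. We need to know how fast it contracts.

\begin{lemma}\label{lem:weight}
There exist a number $\mu\in(0,\frac12)$ and a linear form $w\colon\Z^4\to\R$, positive on $S\smallsetminus\{0\}$, such that $w\circ U=\mu w$.
\end{lemma}

\begin{proof}
The polynomial $t^4-t^2-2t+1$ takes the values $1$ at $0$ and $-\frac3{16}$ at $\frac12$, so it has a root $\mu\in(0,\frac12)$. Set
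\[
w(h_1)=\mu(1+\mu),\qquad w(h_2)=1,\qquad w(h_3)=\mu(1+\mu)^2,\qquad w(h_4)=1+\mu.
\]
The equality $w(Uh_j)=\mu w(h_j)$ is immediate for $j=1,2,4$, and for $j=3$ it is the equation of $\mu$. Since $Uh_5=h_5-h_1$ and $Uh_7=h_7-h_2$, the numbers $w(h_5)=w(h_1)/(1-\mu)$ and $w(h_7)=1/(1-\mu)$ are positive. So is $w(h_6)$, because $h_6=h_5+Uh_1$.
\end{proof}

\section{An obstruction to rationality}

In this section we give a valuative criterion for a point to be strongly irrational. It is a variant of the classical fact that a rational map to an abelian variety is defined at every rational singularity.

\begin{lemma}\label{lem:obstruction}
Let $Y$ be a smooth projective variety with $H^r(Y,\mathcal O_Y)\neq0$ for some $r\geq1$. Let $X$ be a variety whose function field $K$ contains $\C(Y)$, and let $\nu$ be a valuation of $K$ which is trivial on $\C(Y)$. If $\nu$ is centered at a closed point $p$ of $X$, then $(p,0)$ is a strongly irrational point of $X\times\C^k$ for every $k\geq0$.
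\end{lemma}

\begin{proof}
We can extend $\nu$ to the function field of $X\times\C^k$ by giving positive values to the new coordinates, so we may assume that $k=0$. The center of $\nu$ on the normalization of $X$ is a closed point above $p$. Suppose that a neighborhood of this point maps birationally to a variety $V$ with rational singularities. Then $\nu$ is centered at a closed point $q$ of $V$. Replace $V$ by an affine neighborhood of $q$, and choose a projective resolution $W\to V$ on which the rational map to $Y$ is a morphism. We have $H^r(W,\mathcal O_W)=0$.

The closure of the center of $\nu$ on $W$ lies in the fiber above $q$, so it is projective. It maps onto $Y$, since $\nu$ is trivial on $\C(Y)$. Let $Y'$ be a projective resolution of this subvariety. The pullback of holomorphic forms by the surjection $Y'\to Y$ is injective, and by Hodge symmetry so is the map $H^r(Y,\mathcal O_Y)\to H^r(Y',\mathcal O_{Y'})$. But this map factors through $H^r(W,\mathcal O_W)=0$, a contradiction.
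\end{proof}

\section{Bounding the poles of derivatives}\label{sec:poles}

In this section we construct the double cover \eqref{eq:X} and the rings $B_i$ to which Lemma~\ref{lem:charts} will be applied.

\medskip

Set $M=(\Z^4)^3$ and $\Sigma_i=(U^iS)^3$, and let $A_i$ be the union of the copies of $U^iA$ in the three factors. By Theorem~\ref{thm:CDLL}, the pairs $(\Sigma_i,A_i)$ form a toric tower and the rings $\C[\Sigma_i]$ are normal. Each $A_i$ is a basis of the lattice $M$. Extend the form of Lemma~\ref{lem:weight} to $M$ by $w(m_1,m_2,m_3)=w(m_1)+w(m_2)+w(m_3)$, and set
\[
c_i=\max_{a\in A_i}w(a)=\mu^ic_0,\qquad \varepsilon_i=\frac{c_i}{1-2\mu}.
\]
The numbers $\varepsilon_i$ are positive and decreasing, and they satisfy
\begin{equation}\label{eq:eps}
\varepsilon_i-c_i=2\varepsilon_{i+1}.
\end{equation}

Fix a primitive vector $\ell\in S$ whose weight $\rho=w(\ell)$ is at least $\varepsilon_0$, for instance $\ell=h_1+Nh_2$ with $N$ large. Let $t_1,t_2,t_3$ be the monomials with exponents $(\ell,0,0)$, $(0,\ell,0)$, $(0,0,\ell)$. They are part of a system of monomial coordinates on the torus $T=\Spec\C[M]$. Set
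\[
L_j=t_1+jt_2+j^2t_3\quad(1\leq j\leq6),\qquad F=L_1\cdots L_6.
\]
Any three of the $L_j$ are linearly independent, and the lines $L_j=0$ and $L_k=0$ of $\mathbb P^2$ meet at the point $(jk:-j-k:1)$, whose coordinates are nonzero. Hence the equations $L_j=0$ define six smooth prime divisors $D_j$ of $T$, which meet transversely along fifteen disjoint smooth irreducible subvarieties $D_{jk}=D_j\cap D_k$.

\begin{lemma}\label{lem:divisor}
For every $i$, the divisor of $L_j$ on $\Spec\C[\Sigma_i]$ is the closure of $D_j$. In particular:
\begin{enumerate}
\item an element of $\C[\Sigma_i]$ which vanishes on $D_j$ belongs to $L_j\C[\Sigma_i]$;
\item an element of $\C[\Sigma_i][1/F]$ with no pole along $D_1,\dots,D_6$ belongs to $\C[\Sigma_i]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The order of $L_j$ along a torus-invariant prime divisor is the minimum of the orders of $t_1,t_2,t_3$, which are nonnegative. Such a divisor is pulled back from one of the three factors, so two of these orders are zero. This proves the first assertion, and the others follow by normality.
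\end{proof}

Let $K=\C(M)(s)$, where $s^2=F$. Each ring $\C[\Sigma_i][s]$ is integrally closed in $K$. Indeed, if $g+g's$ is integral over it, with $g,g'\in\C(M)$, then taking the trace and the norm shows that $g$ and $g'^2F$ belong to $\C[\Sigma_i]$. As the divisor of $F$ is reduced, $g'$ belongs to $\C[\Sigma_i]$ as well. It follows that the localizations
\[
H_i=\C[\Sigma_i][s,1/F]
\]
are integrally closed in $K$. They are subrings of $H=\C[M][s,1/F]$.

Let $\Gamma$ be the quotient of $M$ by the subgroup generated by $(\ell,-\ell,0)$ and $(0,\ell,-\ell)$, and let $\delta\in\Gamma$ be the common class of the exponents of the $t_k$. We grade $H$ by $\Gamma\times\Z/2\Z$, giving degree $([m],0)$ to $\chi^m$ and degree $(3\delta,1)$ to $s$. The word \emph{homogeneous} will refer to this grading, and a homogeneous element is \emph{even} or \emph{odd} according to the second component of its degree. Since $w$ factors through $\Gamma$, a nonzero homogeneous element $f$ has a \emph{weight} $w(f)\in\R$. For example, $w(L_j)=\rho$ and $w(s)=3\rho$. The derivations $\theta_a$ preserve $H$ and its grading.

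Consider the twenty-one valuations of $\C(M)$ given by the orders of vanishing along the $D_j$ and the $D_{jk}$. Extend each of them to $K$, and call $\mathcal V$ the resulting set. Even elements have integer orders, while $s$ has order $\frac12$ along $D_j$ and order $1$ along $D_{jk}$. The \emph{pole order} of a nonzero homogeneous element $f$ of $H$ is
\[
\pol(f)=\max_{o\in\mathcal V}\big(-o(f)\big)\in\tfrac12\Z.
\]
A regular vector field $\theta$ on $T$ satisfies $o(\theta g)\geq o(g)-1$ for all $o\in\mathcal V$ and $g\in\C(M)$. Since $\theta s=s\,\theta F/(2F)$, the same inequality holds with $gs$ in place of $g$. Therefore, whenever $f$ is homogeneous, $a\in A_i$, and $\partial_af\neq0$, the element $\partial_af$ is homogeneous and
\begin{equation}\label{eq:derivative}
\pol(\partial_af)\leq\pol(f)+1,\qquad w(\partial_af)\geq w(f)-c_i.
\end{equation}

\begin{definition}
We denote by $B_i$ the vector space spanned by the nonzero homogeneous elements $f$ of $H_i$ such that $w(f)\geq\varepsilon_i\pol(f)$.
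\end{definition}

This inequality is preserved by products, and by sums of elements of the same degree. Thus $B_i$ is a graded subring of $H_i$, all of whose nonzero homogeneous elements satisfy the inequality. It contains $\C[\Sigma_i][s]$.

\begin{lemma}\label{lem:closed}
The ring $B_i$ is integrally closed in $K$.
\end{lemma}

\begin{proof}
The integral closure of $B_i$ is contained in $H_i$ and is stable under the group $\Hom(\Gamma\times\Z/2\Z,\C^*)$, so it is spanned by homogeneous elements. Let $f\neq0$ be one of them. Taking a homogeneous component of an equation of integral dependence, we obtain
\[
f^r+b_1f^{r-1}+\dots+b_r=0,
\]
where $b_k\in B_i$ is zero or homogeneous of weight $kw(f)$. For every $o\in\mathcal V$ we deduce that $o(f)\geq\min_k o(b_k)/k\geq-w(f)/\varepsilon_i$. Hence $f\in B_i$.
\end{proof}

The next lemma shows that $B_i$ is toric in low weights. This is where the fifteen nodes are used.

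\begin{lemma}\label{lem:gap}
Let $f$ be a homogeneous element of $B_i$ which does not belong to $\C[\Sigma_i]$. Then
\[
w(f)\geq\varepsilon_i\max\{1,\pol(f)\}.
\]
\end{lemma}

\begin{proof}
If $\pol(f)\geq1$ this holds by definition, so assume that $\pol(f)\leq\frac12$. If $f$ were even, it would have no pole along the $D_j$, and it would belong to $\C[\Sigma_i]$ by Lemma~\ref{lem:divisor}(ii). Thus $f$ is odd. The even element $P=sf$ has nonnegative order along each $D_j$ and positive order along each $D_{jk}$. By the same lemma $P$ belongs to $\C[\Sigma_i]$.

As $P$ is homogeneous, we can write
\[
P=\chi^m\,Q(t_1,t_2,t_3),
\]
where $m=(m_1,m_2,m_3)\in M$ and $Q$ is a nonzero form, of some degree $e$, which is divisible by none of the $t_k$. For each $k$, some monomial of $Q$ does not involve $t_k$. The exponent of the corresponding monomial of $P$ has $k$-th component $m_k$, so $m_k\in U^iS$. Hence $w(m)\geq0$ and $w(P)\geq e\rho$.

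The form $Q$ vanishes at the fifteen points where the six lines $L_j=0$ meet, and each line contains five of them. If $e$ were at most $4$, then $Q$ would be divisible by all six forms $L_j$, which is impossible. Therefore $e\geq5$, and
\[
w(f)=w(P)-3\rho\geq2\rho\geq\varepsilon_i.\qedhere
\]
\end{proof}

We can now prove the result on which the construction rests.

\begin{proposition}\label{prop:barrier}
For all $i\geq0$ and $a\in A_i$ we have $B_i\subset B_{i+1}$ and $\partial_aB_i\subset B_{i+1}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:gap}, all weights occurring in $B_i$ are nonnegative. Since $H_i\subset H_{i+1}$ and $\varepsilon_{i+1}<\varepsilon_i$, this gives the first inclusion.

The derivation $\partial_a$ maps $\C[\Sigma_i]$ into $\C[\Sigma_{i+1}]$, which is contained in $B_{i+1}$. As $\partial_a(1/F)=-\partial_aF/F^2$ and $\partial_as=s\,\partial_aF/(2F)$, it also maps $H_i$ into $H_{i+1}$. It remains to consider a homogeneous element $f$ of $B_i\smallsetminus\C[\Sigma_i]$ with $\partial_af\neq0$. Set $n=\max\{1,\pol(f)\}$. Combining Lemma~\ref{lem:gap} with \eqref{eq:eps} and \eqref{eq:derivative}, we obtain
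\[
w(\partial_af)\geq n\varepsilon_i-c_i=(n-1)\varepsilon_i+2\varepsilon_{i+1}\geq(n+1)\varepsilon_{i+1}\geq\varepsilon_{i+1}\pol(\partial_af).
\]
Thus $\partial_af$ belongs to $B_{i+1}$.
\end{proof}

\begin{remark}
If we had used only the six divisors $D_j$ to define the pole order, the same estimate would have been needed for $n=\frac12$. It would then read $\varepsilon_i-2c_i\geq3\varepsilon_{i+1}$, and a positive sequence with this property exists only if $\mu<\frac13$. Our tower, with $\mu\approx0.426$, is too slow for that.
\end{remark}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We now put the previous results together, keeping the notation of Section~\ref{sec:poles}.

\medskip

Set $R_0=\C[\Sigma_0][s]$. Then $X=\Spec R_0$ is the double cover \eqref{eq:X} of $Z^3$, a normal variety of dimension twelve. Let $(X_i)$ be any Nash sequence of $X$. By Lemma~\ref{lem:closed} and Proposition~\ref{prop:barrier}, we may apply Lemma~\ref{lem:charts}. Each $X_i$ thus has an open subset $\Spec R_i$ with $\C[\Sigma_i]\subset R_i\subset B_i$.

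The weights define a grading of the domain $H$ by the ordered group $\R$. Taking the lowest weight which occurs in an element defines a valuation of $H$, which extends to a valuation $\nu$ of $K$. By Lemma~\ref{lem:gap}, and since $w$ is positive on $\Sigma_i\smallsetminus\{0\}$, every nonconstant homogeneous element of $B_i$ has positive weight. Every element of $R_i$ is therefore the sum of a constant and of an element of positive value. In other words, $\nu$ is centered at a closed point $p_i$ of $X_i$.

On the other hand, the functions $t_1/t_3$, $t_2/t_3$, and $s/t_3^3$ have weight zero, so $\nu$ is trivial on the field they generate. This is the function field of the double cover of $\mathbb P^2$ branched along the sextic $F=0$. The sextic has only nodes, so the minimal resolution $Y$ of the double cover is a K3 surface, and $H^2(Y,\mathcal O_Y)\neq0$. By Lemma~\ref{lem:obstruction} the point $p_i$ is strongly irrational.

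Finally, Nash blowups and normalizations commute with the product by $\C^k$. The Nash sequences of $X\times\C^k$ are thus the sequences $(X_i\times\C^k)$, and Lemma~\ref{lem:obstruction} covers these as well. This completes the proof of Theorem~\ref{thm:main}.\hfill\qed

\section{Growth of multiplicities}

In this section we prove Proposition~\ref{prop:mult}, by producing many functions of small weight on the charts of the normalized Nash blowups.

\medskip

A product with $\C^k$ does not change multiplicities, so we work with the variety $X$ of Section~\ref{sec:proof}. All the rings $R_i$ are now normal. Set $\varphi=t_1/L_1$. This function has weight zero and a simple pole along $D_1$.

\begin{lemma}\label{lem:halving}
For $i\geq2$ there exist $n_i\in\Sigma_i$ such that $\chi^{n_i}\varphi\in R_i$ and the sequence $2^iw(n_i)$ is bounded.
\end{lemma}

\begin{proof}
Let $R_i'$ be the localization of $R_i$ at the monomials of $\C[\Sigma_i]$. To find $n_2$, it is enough to show that $F$ is a unit of $R_2'$. Otherwise there is a valuation $v$ of $K$, nonnegative on $R_2'$, with $v(F)>0$. Choose $j$ such that $v(L_j)$ is maximal. The span of any three of the six forms contains the unit $t_1$, so there is $k\neq j$ such that $v(L_l)=0$ for all $l\neq j,k$. Let $\xi$ be a regular vector field on $T$ such that $\xi t_1,\xi t_2,\xi t_3$ are constant, $\xi L_j=1$, and $\xi L_k=0$. For every $i$ it is a $\C[M]$-linear combination of the $\partial_a$ with $a\in A_i$, so $\xi R_i'\subset R_{i+1}'$. In particular $\xi^2s\in R_2'$. However, setting $\psi=\frac12\sum_{l\neq j,k}\xi L_l/L_l$, we compute
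\[
\xi^2s=s\Big(-\frac1{4L_j^2}+\frac{\psi}{L_j}+\psi^2+\xi\psi\Big).
\]
Both $\psi$ and $\xi\psi$ have nonnegative value, so $v(\xi^2s)=\frac12\big(v(L_j)+v(L_k)\big)-2v(L_j)<0$, a contradiction.

Now suppose that $n_i$ has been found. Choose $a\in A_i$ such that $\kappa=a^*(\ell,0,0)$ is nonzero. Then $a$ lies in the first factor, $\theta_a\varphi=\kappa(\varphi-\varphi^2)$, and
\[
\theta_a(\chi^{n_i}\varphi)=\big(a^*(n_i)+\kappa\big)\chi^{n_i}\varphi-\kappa\,\chi^{n_i}\varphi^2.
\]
Since $\theta_aR_i\subset R_{i+1}$, it follows that $\chi^{n_i}\varphi^2\in R_{i+1}$. As $A_i$ is a basis of $M$, there is a sum $b$ of distinct elements of $A_i$ such that $n_{i+1}=\frac12(n_i+b)$ belongs to $M$. It then belongs to the saturated monoid $\Sigma_{i+1}$. The square of $\chi^{n_{i+1}}\varphi$ lies in the normal ring $R_{i+1}$, and hence so does $\chi^{n_{i+1}}\varphi$. Finally, $w(b)\leq12c_i$ gives
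\[
2^{i+1}w(n_{i+1})\leq2^iw(n_i)+12c_0(2\mu)^i,
\]
and we conclude because $2\mu<1$.
\end{proof}

Fix $i\geq2$, and set $g=\chi^{n_i}\varphi$ and $\eta=w(n_i)$. We have $\eta\geq\varepsilon_i>0$, since $g$ belongs to $B_i$ and has pole order one. For $\tau\in\R$, let $N_i(\tau)$ be the number of elements of $\Sigma_i$ of weight less than $\tau$. Then $N_i(\tau)=N_0(\tau/\mu^i)$, and $N_0(\tau)/\tau^{12}$ tends to a constant $\beta>0$ as $\tau\to\infty$.

The part of weight less than $\tau$ of $\C[\Sigma_i]/(L_1)$ has dimension $N_i(\tau)-N_i(\tau-\rho)$. For each $j\geq0$, choose monomials of $\C[\Sigma_i]$ whose classes form a basis of the part of weight less than $\tau-j\eta$ of this quotient, and multiply them by $g^j$. The resulting elements of $R_i$ are homogeneous of weight less than $\tau$. They are linearly independent, because by Lemma~\ref{lem:divisor}(i) any nontrivial combination of those with a given $j$ has order exactly $-j$ along $D_1$. Setting $q_i=\lfloor\rho/\eta\rfloor$, we see that their number is
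\begin{align*}
\sum_{j\geq0}\big(N_i(\tau-j\eta)-N_i(\tau-j\eta-\rho)\big)
&\geq\sum_{j\geq0}\big(N_i(\tau-j\eta)-N_i(\tau-(j+q_i)\eta)\big)\\
&=\sum_{0\leq j<q_i}N_i(\tau-j\eta)\;\geq\;q_i\,N_i(\tau-\rho).
\end{align*}

Let $\alpha>0$ be the minimum of $\varepsilon_0$ and of the weights of the nonzero elements of $\Sigma_0$. By Lemma~\ref{lem:gap}, the valuation $\nu$ is at least $\alpha\mu^i$ on the maximal ideal $\mathfrak m\subset R_i$ of $p_i$. Hence, for $\tau=r\alpha\mu^i$, the elements above remain linearly independent modulo $\mathfrak m^r$, and
\[
\dim_\C R_i/\mathfrak m^r\geq q_i\,N_0(r\alpha-\rho\mu^{-i}).
\]
Letting $r$ tend to infinity, we find that the multiplicity of $(X_i,p_i)$ is at least $12!\,\beta\alpha^{12}q_i$. The constants $\alpha$ and $\beta$ do not depend on $i$, and by Lemma~\ref{lem:halving} the integer $q_i$ exceeds a fixed positive multiple of $2^i$ for all large $i$. Since every multiplicity is at least one, this proves Proposition~\ref{prop:mult}.\hfill\qed

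\section{An example in dimension four}

This last section is devoted to the proof of Theorem~\ref{thm:four}.

\medskip

We start from the example of \cite{CDLL2}, whose computation we reproduce in order to extend it. Let $e_1,e_2,e_3$ be the standard basis of $\Z^3$, and let $S_0$ be the monoid generated by these vectors and
\[
e_4=(-2,-1,2),\qquad e_5=(1,-1,1),\qquad e_6=(2,-2,1).
\]
Let $S_1$ be the monoid generated by
\begin{gather*}
f_1=(-1,1,0),\qquad f_2=(0,-1,1),\qquad f_3=(3,0,-1),\qquad f_4=e_1,\\
f_5=(-2,3,-1),\qquad f_6=e_4,\qquad f_7=(2,2,-2),\qquad f_8=e_6.
\end{gather*}
Let $V$ be the automorphism of $\Z^3$ for which the vectors $g_j=Ve_j$ are
\begin{gather*}
g_1=(1,-2,1),\qquad g_2=(4,-1,-1),\qquad g_3=(2,-1,0),\\
g_4=(-2,3,-1),\qquad g_5=(-1,-2,2),\qquad g_6=(-4,-3,4).
\end{gather*}
We use the bases $\{e_1,e_4,e_6\}\subset S_0$ and $\{f_1,f_5,f_7\}\subset S_1$ of $\Q^3$. The following tables give the expansion of each remaining generator $m$, and the differences $m-a$ for which $a^*(m)\neq0$.
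\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{l|ccc}
m&m-e_1&m-e_4&m-e_6\\\hline
e_2=2e_1+\frac13e_4-\frac23e_6&f_1&f_7&f_5\\
e_3=2e_1+\frac23e_4-\frac13e_6&f_1+f_2&f_1+f_3&2f_1\\
e_5=e_1+\frac13e_4+\frac13e_6&f_2&f_3&f_1
\end{array}
\]
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{l|ccc}
m&m-f_1&m-f_5&m-f_7\\\hline
f_2=2f_1-f_5&g_1&2g_1&\\
f_3=f_1-f_5+f_7&g_2&g_1+g_2&g_1\\
f_4=2f_1-f_5+\frac12f_7&g_3&g_1+g_3&g_5\\
f_6=3f_1-f_5-\frac12f_7&g_5&g_1+g_5&g_6\\
f_8=3f_1-2f_5+\frac12f_7&g_1+g_3&2g_1+g_3&g_1+g_5
\end{array}
\]
Since $f_5=g_4$, $f_1=g_1+g_4$, and $f_7=g_2+g_4$, these two steps take $S_0$ to $S_1$ and $S_1$ to $VS_0$.

The new observation is that this cycle lifts to the lattice $M=\Z^3\oplus\Z$. We identify $m\in\Z^3$ with $(m,0)$, and write $\widehat m=(m,1)$. Define monoids and bases by
\begin{align*}
\Sigma_0&=\langle S_0,\widehat e_1,\widehat e_3,\widehat e_5\rangle,&A_0&=\{e_1,e_4,e_6,\widehat e_1\},\\
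\Sigma_1&=\langle S_1,\widehat f_1,\widehat f_3,\widehat f_4\rangle,&A_1&=\{f_1,f_5,f_7,\widehat f_1\},
\end{align*}
and extend $V$ to $M$ by the identity on the last factor.

\begin{lemma}\label{lem:lift}
We have $\Sigma_0^{A_0}=\Sigma_1$ and $\Sigma_1^{A_1}=V\Sigma_0$.
\end{lemma}

\begin{proof}
The generators lying in $\Z^3$ contribute the differences listed in the tables. In the first step, the other two generators outside $A_0$ are
\[
\widehat e_5=\widehat e_1+\tfrac13e_4+\tfrac13e_6,\qquad \widehat e_3=\widehat e_1+e_1+\tfrac23e_4-\tfrac13e_6.
\]
The former contributes $f_2$, $\widehat f_3$, and $\widehat f_1$. The latter contributes $f_1+f_2$, $\widehat f_1+f_2$, $\widehat f_1+f_3$, and $\widehat f_1+f_1$. As $\widehat e_1=\widehat f_4$, this proves the first equality. In the second step we have
\[
\widehat f_3=\widehat f_1-f_5+f_7,\qquad \widehat f_4=\widehat f_1+f_1-f_5+\tfrac12f_7.
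\]
The former contributes $g_2$, $\widehat g_1+g_2$, and $\widehat g_1$. The latter contributes $g_3$, $\widehat g_3$, $\widehat g_1+g_3$, and $\widehat g_5$. As $\widehat f_1=\widehat g_1+g_4$, we obtain $\langle VS_0,\widehat g_1,\widehat g_3,\widehat g_5\rangle=V\Sigma_0$.
\end{proof}

Setting $(\Sigma_{i+2},A_{i+2})=(V\Sigma_i,VA_i)$ therefore defines a toric tower in $M$. Let $\lambda\in(0,1)$ be the real root of $t^3+4t-1$, and let $w$ now denote the linear form on $M$ which vanishes on the last factor and satisfies
\[
w(e_1)=1+2\lambda,\qquad w(e_2)=2+\lambda-\lambda^2,\qquad w(e_3)=3+\lambda.
\]
A direct substitution gives $w\circ V=\lambda w$, as well as
\[
w(e_4)=(1-\lambda)(2-\lambda),\qquad w(e_5)=2+2\lambda+\lambda^2,\qquad w(e_6)=1+3\lambda+2\lambda^2.
\]
Thus $w$ is positive on $\Sigma_0\smallsetminus\{0\}$. Since $\Sigma_i\subset\Sigma_{2i}=V^i\Sigma_0$, it is positive on every $\Sigma_i\smallsetminus\{0\}$. The numbers $c_i=\max_{a\in A_i}w(a)$ satisfy $c_{i+2}=\lambda c_i$, so the sums $\tau_i=\sum_{j\geq i}c_j$ are finite and positive.

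Set $u=\chi^{(0,1)}$, let $E$ be the elliptic curve with affine equation $y^2=u^3-u$, and let $K=\C(M)(y)$. This is the fraction field of
\[
G=\bigoplus_{m\in\Z^3}\C(E)\,\chi^m.
\]
Give weight $w(m)$ to the summand $\C(E)\chi^m$. Taking lowest weights defines a valuation $\nu$ of $K$ which is trivial on $\C(E)$. Let $G_{>\tau}$ be the sum of the summands of weight greater than $\tau$, and set
\[
B_i=\C[\Sigma_i]+G_{>\tau_i}.
\]
These form an increasing sequence of subrings of $K$. For $a\in A_i$, the derivation $\theta_a$ acts on $\C(E)$ as a constant multiple of $u\,d/du$, so it preserves each summand of $G$. Hence $\partial_a$ lowers weights by at most $c_i=\tau_i-\tau_{i+1}$. It also maps $\C[\Sigma_i]$ into $\C[\Sigma_{i+1}]$, and so $\partial_aB_i\subset B_{i+1}$.

Choose $m\in S_0$ with $w(m)>\tau_0$, and let $X$ be the spectrum of the subring $\C[\Sigma_0][\chi^my]$ of $B_0$. This is a fourfold with function field $K$. By Lemma~\ref{lem:charts}, its $i$-th iterated Nash blowup has an affine chart whose ring is contained in $B_i$. Every element of $B_i$ is the sum of a constant and of an element of positive value, so $\nu$ is centered at a closed point of this chart. Since $H^1(E,\mathcal O_E)\neq0$, Lemma~\ref{lem:obstruction} shows that every iterated Nash blowup of $X\times\C^{d-4}$ has a strongly irrational point. This completes the proof of Theorem~\ref{thm:four}.\hfill\qed

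\end{document}
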